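# An indirect utility approach to Sonnenschein's problem for market demand

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which functions of prices can be the total demand of utility-maximising consumers with fixed incomes. Sonnenschein raised the question in 1973. Chiappori and Ekeland showed in 1999 that, locally, Walras' law is the only restriction on real-analytic functions. We remove analyticity. With $n$ goods, every positive function of class $C^{2,\alpha}$ which obeys Walras' law is locally the demand of $n$ consumers. With a continuum of consumers, $C^{1,\alpha}$ is enough, whereas some functions which are Hölder continuous of every order below one are a market demand on no open set. We also answer the global question. On any box of prices, a smooth function is the demand of finitely many smooth regular consumers if and only if it passes, with a uniform margin, every revealed preference test on finite sets of prices.

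## 1 Introduction

A supplier usually observes what the market buys, and not what each customer buys. The demand of a single customer is heavily constrained by utility maximisation: its Slutsky matrix is symmetric and negative semi-definite. Total demand inherits the budget identity, known as Walras' law. Whether it inherits anything else decides what consumer theory can say about aggregate data.

Sonnenschein asked this question in two forms. In the first [21], consumers own endowments, and one studies their excess demand. Sonnenschein, Mantel [17] and Debreu [10] showed that, on compact sets of positive prices, continuity, homogeneity and Walras' law are the only restrictions. In the second form [22], incomes are fixed, and one studies market demand. This form is harder, because an individual demand can no longer be multiplied by a scalar function without breaking the budget constraint. Sonnenschein [22] and Diewert [11] treated the value and the first derivatives at one price, and Andreu [4] treated finite sets of prices. The survey of Shafer and Sonnenschein [20] points out that non-negativity of consumption creates global restrictions.

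The main advance is due to Chiappori and Ekeland [7]. They proved that a *real-analytic* function obeying Walras' law is, near any point, the sum of $n$ individual demands, where $n$ is the number of goods. Ekeland and Djitté [12] then studied markets with fewer consumers than goods; see [8] for a survey. The proof in [7] rests on the Cartan–Kähler theorem, which does not extend to smooth data. Ekeland and Nirenberg [13] dispensed with analyticity in a related problem, in which individual budgets are not prescribed. To our knowledge, Sonnenschein's problem has remained open for $C^\infty$ functions, both locally and on a prescribed set of prices. We answer it in three parts:

- near a point, Walras' law is the only restriction on positive functions of class $C^{2,\alpha}$, and $n$ consumers suffice;
- if arbitrary populations are allowed, the critical Hölder exponent for the local statement is exactly $1$;
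- on a prescribed box of prices, the only restrictions on smooth functions are, up to boundary cases, those visible on finite data sets.

Our method resembles the one used by Alasseur, Ekeland, Élie, Hernández Santibáñez and Possamaï [2] to price electricity when customers are coupled through their aggregate consumption. It builds on the $u$-convex analysis of Carlier [6]. One takes the indirect utility as the unknown and expresses consumption by the envelope formula. One then drops the convexity constraint, solves the relaxed problem, checks convexity afterwards, and recovers the primitive object by a $u$-transform. Indirect utilities are also the unknowns in [7].

The difficulty here is that the relaxed problem is a nonlinear system of partial differential equations which loses one derivative. We show that the lost derivative sits in an exact differential, which one consumer can absorb. This step adapts the device introduced by Günther [15] for isometric embeddings.

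Section 2 states the results and Section 3 interprets them. Section 4 sets up and solves the relaxed problem. Sections 5 and 6 deal with the local and the global questions, and Section 7 concludes. Proofs are in the appendices.

## 2 Main results

### 2.1 Agents' objectives and market demand

There are $n\ge2$ goods. An *Agent* has a utility $U:\mathbb R^n_+\to\mathbb R$, continuous and strictly increasing in each coordinate, and an income $w>0$. At prices $p\in(0,\infty)^n$ he solves
$$\max\{U(x):\ x\in\mathbb R^n_+,\ p\cdot x\le w\}.$$
The value of this problem is his indirect utility.

If $x(p)$ is the demand of the Agent $(U,1)$, then $wx(p)$ is the demand of $(U(\cdot/w),w)$. We normalise total income to $1$. The market demand of a *finite economy* is then a convex combination of demands of Agents with unit income, the weights being the incomes. In a general *economy*, the convex combination is replaced by an integral against a probability measure. By homogeneity, this setting covers demand as a function of prices and total income, with fixed income shares.

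### 2.2 Notations and model assumptions

A *box* is a product of non-degenerate compact intervals. A *candidate* is a continuous map $X$ from a set of prices to $\mathbb R^n$ with $p\cdot X(p)=1$. We write $X^\circ(p):=(1/(np_i))_{i\le n}$ for the symmetric Cobb–Douglas demand. Throughout, $\alpha\in(0,1)$.

An Agent is *regular* on a box $P$ if his utility is quasi-concave and, near $P$, his indirect utility is $C^2$, has negative partial derivatives, and has a Hessian which is positive definite on the orthogonal complement of its gradient. His demand on $P$ is then single-valued and positive. He is *smooth* if his indirect utility is $C^\infty$ near $P$.

Let $F$ be a finite set of prices. A family of bundles $(x^p)_{p\in F}$ is *rational* if some Agent with unit income finds $x^p$ optimal at $p$, for every $p\in F$. By Afriat's theorem [1], this depends only on the signs of the numbers $p\cdot x^{p'}-1$.

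A candidate $X$ is *consistent* on $P$ if, for every finite $F\subset P$, the family $(X(p))_{p\in F}$ is a convex combination of rational families. These are finite tests of the kind studied in [5, 18]. The market demand of any economy is consistent, because in finite dimension the mean of a random vector lies in the convex hull of its values.

### 2.3 Decomposition theorems

**Theorem 2.1.** *Let $X$ be a candidate of class $C^{2,\alpha}$ near $\bar p$, with $X(\bar p)\in(0,\infty)^n$. Let $K\ge n$, and let $w_1,\dots,w_K>0$ have sum $1$. There are a box $P$ containing $\bar p$ in its interior and $K$ Agents with these incomes, regular on $P$, whose demands are $C^{1,\alpha}$ and add up to $X$ on $P$. If $X$ is $C^\infty$, the Agents can be taken smooth.*

**Theorem 2.2.** *(i) Let $X$ be a candidate of class $C^{1,\alpha}$ near $\bar p$, with $X(\bar p)\in(0,\infty)^n$. Near $\bar p$, it is the market demand of an economy with a continuum of regular Agents.*

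*(ii) There is a positive candidate on $(0,\infty)^n$, locally Hölder continuous of every order below $1$, which is consistent on no box. It is therefore the market demand of no economy on any non-empty open set.*

**Theorem 2.3.** *Let $X$ be a $C^\infty$ candidate on a box $P$. The following are equivalent.*

*(a) On $P$, $X$ is the market demand of a finite economy of smooth regular Agents.*

*(b) For some $\varepsilon>0$, the candidate $X+\varepsilon(X-X^\circ)$ is consistent on $P$.*

*Moreover, among $C^\infty$ candidates with the $C^3(P)$ norm, those satisfying (a) form an open convex set, whose closure contains every consistent one.*

| Regularity of $X$ | Set of prices | Is $X$ a market demand? |
|---|---|---|
| $C^{2,\alpha}$ or $C^\infty$ | near a point | yes, with $n$ Agents |
| $C^{1,\alpha}$ | near a point | yes, with a continuum of Agents |
| Hölder of every order $<1$ | any open set | not always, whatever the economy |
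| $C^\infty$ | a given box | with finitely many smooth regular Agents, exactly when (b) holds |

*Table 1: Summary of the results, for positive candidates.*

## 3 Economic interpretations and examples

We write $q_i=\log p_i$, and $s_i=p_iX_i$ for the budget shares.

**Income effects do the work.** The Agents of Theorem 2.1 can be chosen so that their substitution effects at $\bar p$ are arbitrarily close to those of Cobb–Douglas consumers. What makes market demand arbitrary is that they consume linearly independent bundles and have suitable income effects.

**The number of Agents is optimal.** This is the classical argument [11]. With fewer than $n$ regular Agents, some $h\ne0$ is orthogonal to all their share vectors at $\bar q$. Then $s(\bar q)\cdot h=0$, and (4.1) below gives $h\cdot Ds(\bar q)h<\sum_is_i(\bar q)h_i^2$. This fails for
$$s(q)=\bar s+(\mathrm{Id}-\bar s\,\mathbf 1^\top)(q-\bar q),$$
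where $\bar s$ is any positive share vector and $\mathbf 1=(1,\dots,1)$, because the left-hand side is then $|h|^2$.

**Market demand cannot be extrapolated.** By Theorem 2.3, a small smooth bump can be added to any smooth regular market demand, provided Walras' law is kept. The result is again such a demand, on the whole box. Analytic functions cannot express this, since they are determined by their values near one point.

**Global restrictions are real.** Take $n=2$ and $s_1=\frac12+\frac14\sin(M(q_1-q_2))$. Near each point this is the demand of two Agents. On a fixed box, it violates inequality (6.2) below once $M$ is large, so it fails a finite test.

## 4 Model specification

From now on we work with log-prices $q$ and shares $s$. Boxes of prices correspond to boxes of log-prices. Let $Z:=\sum_i\partial/\partial q_i$ be the derivative along $\mathbf 1$. In the linear coordinates
$$y_i:=q_i-q_n\quad(i<n),\qquad z:=q_n,$$
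we have $Z=\partial_z$. We identify $s$ with the one-form $\sum_is_i\,dq_i$. Walras' law then reads $s(Z)=1$, that is, $s=dz+\sum_{i<n}s_i\,dy_i$.

### 4.1 Agent's problem

**Definition 4.1.** A $C^2$ function $V$ on an open set of log-prices is an *admissible potential* if, at every point, $\partial V/\partial q_i>0$ for all $i$ and
$$D^2V(h,h)<\sum_i\frac{\partial V}{\partial q_i}h_i^2\qquad\text{whenever } h\neq0 \text{ and } dV(h)=0.\tag{4.1}$$
Its *share form* is $\sigma_V:=dV/ZV$.

Admissibility at a point is an open condition on the first two derivatives. The Hessian of $p\mapsto V(\log p)$ in the direction $(p_ih_i)_i$ is the left-hand side of (4.1) minus the right-hand side. So, for a regular Agent with unit income, minus the indirect utility is an admissible potential $V$. By the envelope formula (Roy's identity), his shares are $\sigma_V$. The converse also holds.

**Proposition 4.2.** *Let $V$ be admissible near a box $Q$. There is an Agent with unit income, regular on $e^Q$, whose shares on $Q$ are $\sigma_V$. He is smooth if $V$ is $C^\infty$. Near the bundles he buys, his direct utility is at least as smooth as his demand.*

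### 4.2 The aggregation problem

We must therefore find admissible potentials such that
$$\Phi(V_1,\dots,V_n):=\sum_{k=1}^nw_k\frac{dV_k}{\partial_zV_k}=s.\tag{4.2}$$
In the *relaxed problem* we forget admissibility and only ask that $\partial_zV_k>0$. The next result solves it near linear potentials. Its $C^2$ estimate will let us restore admissibility.

**Proposition 4.3.** *Let $(y,z)$ be the coordinates of $\mathbb R^{n-1}\times\mathbb R$, let $L>0$, and let $\mathbb T:=(\mathbb R/4L\mathbb Z)^n$. Let $w_1,\dots,w_n>0$ have sum $1$. Let $\ell=(\ell_1,\dots,\ell_n)$ be linearly independent linear functions with $\partial_z\ell_k=1$. There are $\eta,C>0$ with the following property.*

*Let $v^0\in C^\infty(\mathbb T)^n$ satisfy $\|v^0\|_{C^4}\le\eta$. Let $\beta$ be a one-form on $\mathbb T$ with no $dz$ component and $\|\beta\|_{C^{2,\alpha}}\le\eta$. Then there is $v\in C^{2,\alpha}(\mathbb T)^n$ with $\partial_z(\ell_k+v_k)>0$ for all $k$, and*
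$$\Phi(\ell+v)=\Phi(\ell+v^0)+\beta\ \text{ on }\{|z|\le L\},\qquad\|v-v^0\|_{C^{2,\alpha}}\le C\|\beta\|_{C^{2,\alpha}}.$$
*If $\beta$ is $C^\infty$, so is $v$.*

## 5 Local decomposition

By a change of units we take $\bar q=0$, and we put $\bar s:=s(0)$.

### 5.1 An explicit first-order solution

The following is a form of the classical result at one point [22, 11].

**Lemma 5.1.** *Let $s$ be $C^1$ near $0$, with $s(Z)=1$ and $\bar s$ positive. Let $w_1,\dots,w_n>0$ have sum $1$. There are linearly independent positive share vectors $\bar s_k$, and vectors $b_k\perp\mathbf 1$, such that the potentials*
$$V^0_k(q):=(\bar s_k\cdot q)(1+b_k\cdot q)$$
*are admissible near $0$, and $s-\Phi(V^0)$ vanishes at $0$ together with its derivative.*

After a magnification around $0$, the error $s-\Phi(V^0)$ becomes a small form $\beta$, which Proposition 4.3 removes. This gives Theorem 2.1.

### 5.2 Less regular candidates

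For Theorem 2.2(i), we produce each high frequency of $s$ by a population of Agents with oscillating potentials. The construction is in the spirit of Nash's corrugations [19].

**Lemma 5.2.** *Let $\bar\ell(q):=\bar s\cdot q$, $i<n$ and $e\in\{-1,1\}$. There is $c>0$, depending only on $\bar s$ and $n$, with the following property. Let $\lambda>0$ and $a\in C^\infty(\mathbb R^n)$ satisfy, everywhere,*
$$\lambda^{-1}+|a|+\lambda^{-1}|Da|+\lambda^{-2}|D^2a|\le c.$$
*Then the potentials $V_\vartheta:=\bar\ell+\lambda^{-2}a\cos(\lambda^2\bar\ell+e\lambda y_i+\vartheta)$ are admissible on $\mathbb R^n$, and*
$$\frac1{2\pi}\int_0^{2\pi}\sigma_{V_\vartheta}\,d\vartheta=d\bar\ell-\frac e\lambda\Big(\frac1{\sqrt{1-a^2}}-1\Big)dy_i+\frac1{\lambda^2}\,\Gamma\Big(a,\frac{da}\lambda,\frac1\lambda\Big).\tag{5.1}$$
*Here $\Gamma$ is a fixed map, smooth on a neighbourhood of the closure of the range of its arguments.*

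## 6 Global decomposition

Fix a box $Q$. Let $\mathcal M$ be the set of finite convex combinations of forms $\sigma_V|_Q$, where $V$ is $C^\infty$ and admissible near $Q$. By Section 4.1, $\mathcal M$ is the set described in Theorem 2.3(a).

**Proposition 6.1.** *$\mathcal M$ is open, for the $C^3(Q)$ norm, among smooth forms with $s(Z)=1$.*

It remains to approximate consistent candidates by elements of $\mathcal M$. Call a potential *concave* if it is $C^\infty$ and admissible on $\mathbb R^n$, and $p\mapsto V(\log p)$ is concave. We first smooth the finite data, as in Afriat [1] and Chiappori and Rochet [9].

**Lemma 6.2.** *Let $s$ be consistent on $Q$, let $F\subset Q$ be finite, and let $\delta>0$. Some finite convex combination $S$ of share forms of concave potentials satisfies $|S-s|_\infty\le\delta$ on $F$.*

Agreement on a fine grid does not directly control $S$ between grid points. It does so after averaging over income. For a probability density $\chi\in C_c^\infty(\mathbb R)$, put
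$$M_\chi f(q):=\int\chi(t)f(q+t\mathbf 1)\,dt.$$
The next lemma is a localised and discretised version of Hildenbrand's law of demand [16].

**Lemma 6.3.** *There is a constant $C_\chi$ such that the following holds. Let $V$ be a concave potential, let $\delta\in[0,1]$, and let $\pi:\mathbb R^n\to\mathbb R^n$ be Borel with $|\pi(q)-q|_\infty\le\delta$. For all $q$ and all $|h|_\infty\le1$,*
$$h\cdot\big[M_\chi\sigma_V(q+h)-M_\chi(\sigma_V\circ\pi)(q)\big]\le C_\chi\big(|h|_\infty^2+\delta\big).\tag{6.1}$$

**Proposition 6.4.** *Let $s$ be continuous and consistent on $Q$. Let $J$ be a compact set such that $J+(\operatorname{supp}\chi)\mathbf 1$ lies in the interior of $Q$. There are finite convex combinations $S_N$ of share forms of concave potentials such that $M_\chi S_N\to M_\chi s$ uniformly on $J$. In particular, if $q,q+h\in J$ and $|h|_\infty\le1$, then*
$$h\cdot\big[M_\chi s(q+h)-M_\chi s(q)\big]\le C_\chi|h|_\infty^2.\tag{6.2}$$

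Inequality (6.2) gives Theorem 2.2(ii). Propositions 6.1 and 6.4 together give Theorem 2.3.

## 7 Conclusion

Analyticity is not needed in Sonnenschein's problem, but some regularity is. Locally, utility maximisation places no restriction on positive $C^{2,\alpha}$ functions beyond Walras' law. Globally, the smooth regular market demands are exactly the interior of the set of smooth candidates that pass all finite tests.

Three points are not settled here. We do not know whether finitely many Agents suffice for $C^{1,\alpha}$ candidates. We do not treat the Lipschitz endpoint of Theorem 2.2. Finally, Theorem 2.3 gives no bound on the number of Agents.

## A Some analysis

Given a coupling $u(p,x)$, the *$u$-transform* of a function $\psi(p)$ is $\psi^\star(x):=\sup_p\{u(p,x)-\psi(p)\}$, as in [2, 6]. Besides the inverse and implicit function theorems in Banach spaces, we use four classical facts.

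**(A1) Schauder's estimate** [14]. On a flat torus, let $\Delta^{-1}$ be the inverse of the Laplacian on functions of mean zero. Then $\Delta^{-1}\partial_j$ is bounded from $C^{1,\alpha}$ to $C^{2,\alpha}$.

**(A2) Extension** [23, Chapter VI]. For a box $Q$, there is a linear extension operator which is bounded from $W^{m,\infty}(Q)$ to $W^{m,\infty}(\mathbb R^n)$ for every $m$.

**(A3) Dyadic decomposition** [24, Chapter VI]. A compactly supported $f\in C^{1,\alpha}(\mathbb R^n)$ is a uniformly convergent sum $\sum_{j\ge0}f_j$ of smooth functions with $\|D^mf_j\|_\infty\le C_m2^{j(m-1-\alpha)}$ for all $m\ge0$.

**(A4) Takagi's function** [3]. The function $\mathcal T(t):=\sum_{j\ge0}2^{-j}\operatorname{dist}(2^jt,\mathbb Z)$ takes values in $[0,1]$, is Hölder continuous of every order below $1$, and is nowhere differentiable.

## B Proofs of Section 4

**Proof of Proposition 4.2.** Take a box $Q'$ which contains $Q$ in its interior and near which $V$ is admissible. Put $P':=e^{Q'}$ and $W(p):=-\exp(-\Lambda V(\log p))$. The Hessian of $W$ in the direction $(p_ih_i)_i$ is
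$$\Lambda e^{-\Lambda V}\Big[D^2V(h,h)-\sum_i\frac{\partial V}{\partial q_i}h_i^2-\Lambda\,dV(h)^2\Big].$$
By (4.1) and compactness, it is negative definite on $P'$ for large $\Lambda$. We fix such a $\Lambda$.

Let $\mu(p):=p\cdot\nabla W(p)$ and $x(p):=\nabla W(p)/\mu(p)$. The shares of $x(p)$ are $\sigma_V$. Choose constants with $0<\mu_-\le\mu\le\mu_+$ on $P'$, and put $\varphi(t):=\max(\mu_-t,\mu_+t)$. By concavity of $W$ on the convex set $P'$,
$$W(p)-W(p')\le\mu(p')\big(p\cdot x(p')-1\big)\le\varphi\big(p\cdot x(p')-1\big).\tag{B.1}$$
Let $-U$ be the $u$-transform of $-W$ for the coupling $u(p,x)=-\varphi(p\cdot x-1)$, that is,
$$U(x):=\min_{p\in P'}\{\varphi(p\cdot x-1)-W(p)\}.$$
This function is continuous and strictly increasing. It is quasi-concave, because its upper level sets are intersections of half-spaces.

Taking $p=p'$ shows that $U(x)\le-W(p')$ whenever $p'\cdot x\le1$. By (B.1), equality holds at $x=x(p')$. So $x(p')$ is optimal, and the indirect utility on $P'$ is $-W$. In particular the Agent is regular.

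Let $p'$ be interior to $P'$ and let $x$ be any optimal bundle. Then $p'\cdot x=1$, and $W(p)\le W(p')$ for all $p\in P'$ with $p\cdot x=1$. Hence $x$ is proportional to $\nabla W(p')$, and $x=x(p')$.

Finally, suppose that $Dx(p)h=0$. Differentiating $p\cdot x=1$ gives $h\cdot x=0$. Differentiating $\nabla W=\mu x$ then gives $D^2W(h,h)=0$, so $h=0$. Thus $p\mapsto x(p)$ is a local diffeomorphism, and the last claim follows from $U(x(p))=-W(p)$. ∎

**Proof of Proposition 4.3.** Let $E:=C^{2,\alpha}(\mathbb T)$, with a translation-invariant norm. In this proof $\partial_1,\dots,\partial_n$ are the derivatives in the coordinates $(y,z)$. We introduce extra unknowns $g_k$, and arrange for $1+g_k$ to equal $1/\partial_zV_k$.

*Step 1: the lost derivative is exact.* For $g,v\in E^n$, the one-form $\gamma:=\sum_kw_kg_k\,dv_k$ is only $C^{1,\alpha}$. Put
$$B(g,v):=\sum_j\Delta^{-1}\partial_j\gamma_j,\qquad R(g,v):=\gamma-dB(g,v).$$
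By (A1), $B$ is a bounded bilinear map into $E$. If $\langle\gamma_i\rangle$ denotes the mean of $\gamma_i$ over $\mathbb T$, then
$$R_i=\langle\gamma_i\rangle+\sum_j\Delta^{-1}\partial_j(\partial_j\gamma_i-\partial_i\gamma_j),$$
$$\partial_j\gamma_i-\partial_i\gamma_j=\sum_kw_k(\partial_jg_k\,\partial_iv_k-\partial_ig_k\,\partial_jv_k).$$
The second derivatives of $v$ have cancelled, so the last expression is $C^{1,\alpha}$. By (A1) again, $R$ is a bounded bilinear map into $E^n$. Both $B$ and $R$ commute with translations.

*Step 2: integration in $z$.* Fix a smooth $4L$-periodic function $\varpi(z)$, of mean $1$, which vanishes on $[-L,L]$. For $f\in E$, let $f^\flat(y)$ be the mean of $f$ in $z$. Let $If$ be the primitive in $z$ of $f-\varpi f^\flat$ which has mean zero in $z$.

Taking this primitive is a convolution in $z$ with a bounded kernel. So $I$ is bounded on $E$. Moreover $\partial_zIf=f$ on $\{|z|\le L\}$.

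*Step 3: an invertible map.* For $\xi=(g,v)$ near $0$ in $E^{2n}$, define $G=(G_1,G_2,G_3)\in E^n\times E^{n-1}\times E$ by
$$G_1:=\sum_kw_kg_k\,d\ell_k+R(g,v),\qquad G_2:=\Big(v_k+I\frac{g_k}{1+g_k}\Big)_{k<n},\qquad G_3:=\sum_kw_kv_k+B(g,v).$$
Since $E$ is a Banach algebra, $G$ is $C^\infty$. We have $G(0)=0$, and
$$DG(0)(g,v)=\Big(\sum_kw_kg_k\,d\ell_k,\ (v_k+Ig_k)_{k<n},\ \sum_kw_kv_k\Big).$$
This map is invertible. The first component determines $g$, because the $d\ell_k$ form a basis. The second then determines $v_1,\dots,v_{n-1}$, and the third determines $v_n$.

Hence $G$ is a diffeomorphism from a small open ball $\mathfrak B$ centred at $0$ onto a neighbourhood of $0$, and $G^{-1}$ is Lipschitz near $0$. We take $\mathfrak B$ so small that $1+\partial_zv_k>0$ on it.

With $V_k:=\ell_k+v_k$, expanding the products gives
$$\sum_kw_k(1+g_k)\,dV_k=\sum_kw_k\,d\ell_k+G_1(\xi)+dG_3(\xi).\tag{B.2}$$
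Also, on $\{|z|\le L\}$ and for $k<n$,
$$\partial_zG_{2,k}(\xi)=\partial_zV_k-\frac1{1+g_k}.\tag{B.3}$$

*Step 4: the solution.* Put $g^0_k:=(1+\partial_zv^0_k)^{-1}-1$ and $\xi^0:=(g^0,v^0)$. Then $\|\xi^0\|=O(\eta)$. At $\xi^0$, the left-hand side of (B.2) is $\Phi(\ell+v^0)$, and (B.3) vanishes.

For small $\eta$, there is $\xi=(g,v)\in\mathfrak B$ with
$$G(\xi)=G(\xi^0)+(\beta,0,0),\qquad\|\xi-\xi^0\|\le C\|\beta\|.\tag{B.4}$$
By (B.2),
$$\sum_kw_k(1+g_k)\,dV_k=\Phi(\ell+v^0)+\beta.\tag{B.5}$$
By (B.3), $(1+g_k)\partial_zV_k=1$ on $\{|z|\le L\}$ for $k<n$. The $dz$ component of (B.5) reads $\sum_kw_k(1+g_k)\partial_zV_k=1$. So the same equality holds for $k=n$. On $\{|z|\le L\}$, the left-hand side of (B.5) is therefore $\Phi(\ell+v)$, as required.

*Step 5: smoothness.* Suppose that $\beta$ is $C^\infty$. Then so is the right-hand side $f$ of the equation in (B.4). For $t\in\mathbb R^n$, let $\tau_t$ be the translation by $t$, and put $G^t:=\tau_t\circ G\circ\tau_{-t}$.

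The map $G^t$ is $G$ with $\varpi$ replaced by $\tau_t\varpi$. So $(t,\xi')\mapsto G^t(\xi')-\tau_tf$ is $C^\infty$. By the implicit function theorem, the equation $G^t(\xi')=\tau_tf$ has, for small $t$, a solution $\xi(t)\in\mathfrak B$ which is $C^\infty$ in $t$.

The translate $\tau_t\xi$ also lies in $\mathfrak B$ and solves this equation, and $G^t$ is injective on $\mathfrak B$. Hence $\tau_t\xi=\xi(t)$. Evaluating at any point of $\mathbb T$ shows that $\xi$ is $C^\infty$. ∎

## C Proofs of Section 5

**Proof of Lemma 5.1.** Let $(\mathrm e_k)$ be the canonical basis and $w:=(w_1,\dots,w_n)$. For small $t>0$, the vectors $\bar s_k:=\bar s+t(\mathrm e_k-w)$ are positive, have coordinate sum $1$, and satisfy $\sum_kw_k\bar s_k=\bar s$. They are affinely independent, and hence linearly independent.

Let $(\bar s_k^*)$ be the dual basis, and put $b_k:=w_k^{-1}Ds(0)\bar s_k^*$. Walras' law gives $\mathbf 1^\top Ds(0)=0$, so $b_k\perp\mathbf 1$. By construction, $\sum_kw_kb_k\bar s_k^\top=Ds(0)$.

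At $0$, the gradient of $V^0_k$ is $\bar s_k$, and its Hessian is $H_k=\bar s_kb_k^\top+b_k\bar s_k^\top$. We have $h\cdot H_kh=0$ for $h\perp\bar s_k$, so (4.1) holds. Finally $\sigma_{V_k^0}(0)=\bar s_k$ and
$$D\sigma_{V^0_k}(0)=(\mathrm{Id}-\bar s_k\mathbf 1^\top)H_k=b_k\bar s_k^\top.$$
Summing with the weights $w_k$ gives the claim. ∎

**Proof of Theorem 2.1.** We may assume $K=n$. Otherwise we split the Agents into $n$ non-empty groups, and give the members of a group the same shares.

Take $V^0$ from Lemma 5.1. Let $\ell_k(q):=\bar s_k\cdot q$ and $L:=1$. Let $\zeta$ be a smooth function, equal to $1$ near $0$ and supported in the cube $(-1,1)^n$ of the coordinates $(y,z)$. For small $\varepsilon>0$, define on $\mathbb T$
$$v^0_k(q):=\varepsilon\,\zeta(q)(\bar s_k\cdot q)(b_k\cdot q),\qquad\beta:=\zeta(q)\sum_i\big(s-\Phi(V^0)\big)_i(\varepsilon q)\,dq_i.$$
Near $0$, we have $(\ell_k+v^0_k)(q)=\varepsilon^{-1}V^0_k(\varepsilon q)$. Moreover $\|v^0\|_{C^4}=O(\varepsilon)$ and $\beta(Z)=0$. Since $s-\Phi(V^0)$ is $C^{2,\alpha}$ and vanishes at $0$ with its derivative, $\|\beta\|_{C^{2,\alpha}}=O(\varepsilon^2)$.

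Proposition 4.3 gives $v$ with $\|v-v^0\|_{C^{2,\alpha}}=O(\varepsilon^2)$. Put $V_k(q):=\varepsilon(\ell_k+v_k)(q/\varepsilon)$. Then $\Phi(V)=s$ near $0$, and
$$\nabla V_k(0)=\bar s_k+O(\varepsilon^2),\qquad D^2V_k(0)=H_k+O(\varepsilon).$$
For small $\varepsilon$, each $V_k$ is thus admissible at $0$, and hence near $0$. It is $C^{2,\alpha}$, and it is $C^\infty$ if $s$ is. Proposition 4.2 provides the Agents. ∎

**Proof of Lemma 5.2.** Write $\psi:=\lambda^2\bar\ell+e\lambda y_i+\vartheta$, $b:=da/\lambda$ and $V:=V_\vartheta$. Since $Z\bar\ell=1$ and $Zy_i=0$, a direct computation gives
$$ZV=1-a\sin\psi+\lambda^{-1}b(Z)\cos\psi,$$
$$\sigma_V=d\bar\ell+\frac1\lambda\cdot\frac{-ea\sin\psi\,dy_i+\cos\psi\,\big(b-b(Z)\,d\bar\ell\big)}{1-a\sin\psi+\lambda^{-1}b(Z)\cos\psi}.\tag{C.1}$$
For small $c$, we thus have $\partial V/\partial q_j\ge\bar s_j/2$ for all $j$.

Let $|h|=1$ and $dV(h)=0$. By (C.1), $d\bar\ell(h)=O(1/\lambda)$, so $d\psi(h)=O(\lambda)$. Therefore
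$$D^2V(h,h)=\lambda^{-2}\big[D^2a(h,h)\cos\psi-2\,da(h)\,d\psi(h)\sin\psi-a\,d\psi(h)^2\cos\psi\big]=O(c).$$
So (4.1) holds for small $c$.

At a fixed $q$, averaging over $\vartheta$ is the same as averaging over $\psi$. The average of the second fraction in (C.1) is a smooth function of $(a,b,\lambda^{-1})$ near $0$. When the last argument is $0$, the term in $\cos\psi$ has mean zero. The mean of $-a\sin\psi/(1-a\sin\psi)$ is $1-(1-a^2)^{-1/2}$. Taylor's formula in the last argument gives (5.1). ∎

**Proof of Theorem 2.2(i).** Extend $s_1,\dots,s_{n-1}$ from a neighbourhood of $0$ to compactly supported $C^{1,\alpha}$ functions. Write $s_i=\sum_js_{ij}$ as in (A3). Fix $A_0>0$ with $2\sqrt{A_0}\le c/2$.

For $i<n$, $j\ge j_0$ and $\lambda:=2^j$, define
$$A_{+1}:=A_0,\qquad A_{-1}:=A_0+\lambda^{1+\alpha/2}s_{ij},\qquad a_e:=\big(1-(1+A_e)^{-2}\big)^{1/2}.$$
By (A3), if $j_0$ is large then $A_e\in[A_0/2,2A_0]$. It follows that $a_e\le2\sqrt{A_0}$, and that $|D^ma_e|\le C_m\lambda^{m-\alpha/2}$ for $m\ge1$. Increasing $j_0$ if needed, Lemma 5.2 applies to every $a_e$.

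For each $(i,j,e)$, take a population of mass $\lambda^{-\alpha/2}$, with potentials $V_\vartheta$ built from $a_e$ and $\vartheta$ uniformly distributed. Since $(1-a_e^2)^{-1/2}-1=A_e$, formula (5.1) shows that the two populations $e=\pm1$ together contribute
$$2\lambda^{-\alpha/2}\,d\bar\ell+s_{ij}\,dy_i+\mathcal E_{ij},\qquad\|D^m\mathcal E_{ij}\|_\infty\le C\lambda^{m-2-\alpha/2}\quad(m\le3).$$
By interpolation, $\|\mathcal E_{ij}\|_{C^{2,\alpha/4}}\le C\lambda^{-\alpha/4}$, which is summable in $j$.

Let $\omega$ be the total mass of all these populations, and let $S$ be their total contribution. Near $0$,
$$s-S=dz-\omega\,d\bar\ell+\sum_{i<n}\sum_{j<j_0}s_{ij}\,dy_i-\sum_{i<n}\sum_{j\ge j_0}\mathcal E_{ij},$$
which is of class $C^{2,\alpha/4}$.

The components of $S$ lie in $[0,\omega]$ and have sum $\omega$, and $\omega\to0$ as $j_0\to\infty$. For large $j_0$, the form $(s-S)/(1-\omega)$ is therefore positive at $0$ and obeys Walras' law. Theorem 2.1 represents it near $0$ by $n$ Agents, to whom we give total mass $1-\omega$. Proposition 4.2 turns the other potentials into Agents on the same box. ∎

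## D Proofs of Section 6

### D.1 Technical results

**Proof of Proposition 6.1.** A convex combination which puts positive weight on an interior point is an interior point. So it suffices to show that each $\sigma_V$ is interior to $\mathcal M$.

Let $V$ be smooth and admissible on an open box $Q_1\supset Q$. Since $ZV>0$ and $Q_1$ is convex, the map $\Psi:=(y,V)$ is a diffeomorphism from $Q_1$ onto an open set. Call the new coordinates $(y,z')$. Then $Z=(ZV)\,\partial_{z'}$.

Let $c_1,\dots,c_n\in\mathbb R^{n-1}$ be affinely independent, with sum $0$. Choose them so small that the functions $V+c_k\cdot y$ are admissible on $Q$. Put $\ell_k:=z'+c_k\cdot y$ and $w_k:=1/n$. The $\ell_k$ are linearly independent, and $\Phi(\ell)=dz'$ in the new coordinates. Take $L$ with $\Psi(Q)\subset(-L,L)^n$.

Let $s$ be smooth on $Q$, with $s(Z)=1$. The form $(ZV)(s-\sigma_V)$ vanishes on $Z$, so it is a combination of the $dy_i$. Extend its coefficients by (A2), multiply them by a fixed cut-off function equal to $1$ near $Q$, and transport them by $\Psi$. This gives a smooth form $\beta$ on $\mathbb T$, with no $dz'$ component, such that
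$$\|\beta\|_{C^{2,\alpha}}\le C\|s-\sigma_V\|_{C^3(Q)}.$$
If the right-hand side is small, Proposition 4.3 with $v^0=0$ gives smooth potentials $V_k:=(\ell_k+v_k)\circ\Psi$. On $Q$ they satisfy
$$\frac1n\sum_k\frac{dV_k}{ZV_k}=\frac{dV+(ZV)(s-\sigma_V)}{ZV}=s.$$
They are $C^2$-close to $V+c_k\cdot y$. Hence they are admissible on $Q$, and so near $Q$. ∎

**Proof of Lemma 6.2.** It suffices to approximate one rational family. Let $p^t$ be the distinct prices, $x^t$ the bundles, and $U$ the utility. Put $a_{t't}:=p^{t'}\cdot x^t-1\ge-1$, and let $r_t$ be the number of distinct values $U(x^{t'})$ larger than $U(x^t)$.

By optimality and monotonicity, $a_{t't}>0$ if $r_{t'}>r_t$, and $a_{t't}\ge0$ if $r_{t'}=r_t$. Let $a_*\in(0,1]$ be a lower bound for the positive numbers $a_{t't}$. Put
$$W_t:=-(a_*/2)^{r_t},\qquad\lambda_t:=|W_t|/a_*.$$
We claim that
$$W_{t'}\le W_t+\lambda_ta_{t't}.\tag{D.1}$$
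If $r_{t'}>r_t$, the right-hand side is non-negative. If $r_{t'}=r_t$, the inequality is clear. If $r_{t'}<r_t$, then $W_{t'}\le2W_t/a_*\le W_t-\lambda_t$. This proves (D.1).

Let $H(p):=\sum_i\log p_i$, and let $H_t$ be its tangent affine function at $p^t$. For $\varepsilon,\Lambda>0$, put
$$m_t(p):=W_t+\lambda_t(p\cdot x^t-1)+\varepsilon H_t(p),\qquad W(p):=\varepsilon H(p)-\frac1\Lambda\log\sum_te^{-\Lambda m_t(p)}.$$
The function $W$ is smooth, has a positive gradient, and has a negative definite Hessian. So $V(q):=W(e^q)$ is a concave potential.

By (D.1) and the strict concavity of $H$, we have $m_t(p^t)<m_{t'}(p^t)$ for $t'\ne t$. Hence $\nabla W(p^t)\to\lambda_tx^t+2\varepsilon\nabla H(p^t)$ as $\Lambda\to\infty$. Taking $\varepsilon$ small and then $\Lambda$ large, the bundle $\nabla W(p^t)/(p^t\cdot\nabla W(p^t))$ is as close to $x^t$ as we wish. ∎

**Proof of Lemma 6.3.** Write $\sigma:=\sigma_V$. At log-prices $q'$, the bundle chosen at $q$ costs
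$$k(q,q'):=\sum_i\sigma_i(q)e^{q_i'-q_i}.$$
By concavity, $k(q,q')\le1$ implies $V(q')\le V(q)$, and $k(q,q')<1$ implies $V(q')<V(q)$. So we never have both $k(q,q')\le1$ and $k(q',q)<1$.

Let $\eta:=|h|_\infty$ and $\gamma:=\eta^2+\delta$. For real $t$ and $t'$, put
$$q_t:=\pi(q+t\mathbf 1),\quad q'_{t'}:=q+h+t'\mathbf 1,\quad a(t):=h\cdot\sigma(q_t),\quad b(t'):=h\cdot\sigma(q'_{t'}).$$
Since $e^r\le1+r+r^2$ for $|r|\le1$,
$$k(q_t,q'_{t'})\le e^{t'-t+a(t)+\gamma},\qquad k(q'_{t'},q_t)\le e^{t-t'-b(t')+\gamma}.$$
Hence the sets $\mathsf A:=\{t'\le t-a(t)-\gamma\}$ and $\mathsf B:=\{t<t'+b(t')-\gamma\}$ are disjoint in the $(t,t')$ plane. In other words, the functions
$$f_1:=\mathbb 1_{\mathsf A}-\mathbb 1_{\{t'\le t\}},\qquad f_2:=\mathbb 1_{\mathsf B}-\mathbb 1_{\{t<t'\}}$$
satisfy $f_1+f_2\le0$. Both are bounded by $1$ and vanish outside $\{|t-t'|\le\eta+\gamma\}$. Moreover
$$\int f_1\,dt'=-a(t)-\gamma,\qquad\int f_2\,dt=b(t')-\gamma.$$

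Integrate $f_1+f_2\le0$ against $\chi(t)$. In the term containing $f_2$, replace $\chi(t)$ by $\chi(t')$. The resulting error is at most
$$\iint_{|t-t'|\le\eta+\gamma}|\chi(t)-\chi(t')|\,dt\,dt'\le\|\chi'\|_{L^1}(\eta+\gamma)^2.$$
We obtain $\int\chi\,(b-a)\le2\gamma+\|\chi'\|_{L^1}(\eta+\gamma)^2$. Since $\eta,\delta\le1$, this gives (6.1). ∎

**Proof of Proposition 6.4.** Let $\delta:=1/N$, and let $\pi$ be a Borel nearest-point map to the lattice $\delta\mathbb Z^n$. Let $S_N$ be given by Lemma 6.2 for $F:=Q\cap\delta\mathbb Z^n$. Inequality (6.1) is preserved by convex combinations, so it holds for $S_N$.

Let $q\in J$ and $h=\pm\sqrt\delta\,\mathrm e_i$. Applying (6.1) at the point $q-h$ gives
$$\pm\big[M_\chi S_N(q)-M_\chi(S_N\circ\pi)(q-h)\big]_i\le2C_\chi\sqrt\delta.$$
For large $N$, the points $\pi(q-h+t\mathbf 1)$, with $t\in\operatorname{supp}\chi$, all lie in $F$. There $S_N$ is within $\delta$ of $s$, and $s$ is uniformly continuous. So $M_\chi(S_N\circ\pi)(q-h)\to M_\chi s(q)$, uniformly in $q\in J$ and in the choice of $h$. Using both signs, we get $M_\chi S_N\to M_\chi s$ uniformly on $J$.

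For (6.2), apply (6.1) to $S_N$ with $\pi$ the identity and $\delta=0$, and let $N\to\infty$. ∎

### D.2 Proof of Theorem 2.3

By Proposition 4.2, the elements of $\mathcal M$ are consistent. The set $\mathcal M$ is convex, and it is open by Proposition 6.1. It contains the constant form $s^\circ:=\mathbf 1/n$, which corresponds to $X^\circ$ and to the potential $\sum_iq_i$. Openness shows at once that (a) implies (b).

We now prove that every smooth consistent $s$ lies in the $C^3(Q)$ closure $\overline{\mathcal M}$. By a change of units, we may assume that $Q$ is centred at $0$.

Fix $\kappa\in(0,1)$. If $V$ is admissible on $\mathbb R^n$, then so is $q\mapsto V(\kappa q+q^0)$ for every $q^0$. Indeed, after cancelling one factor $\kappa$, the left-hand side of (4.1) is multiplied by $\kappa$, and the right-hand side is positive. The share form of this potential has components $\sigma_V(\kappa q+q^0)$.

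Take $\chi$, and a smooth probability density $\rho$ on $\mathbb R^n$, supported so close to $0$ that Proposition 6.4 applies to $J:=\kappa Q-\operatorname{supp}\rho$. The function
$$q\longmapsto(\rho*M_\chi S_N)(\kappa q)$$
is an average of share forms of the kind just described, with $q^0$ ranging over a compact set. Approximating this average by finite convex combinations shows that it belongs to $\overline{\mathcal M}$.

As $N\to\infty$, it converges in $C^3(Q)$ to $(\rho*M_\chi s)(\kappa\,\cdot)$, because the derivatives fall on $\rho$. Shrinking the supports of $\rho$ and $\chi$, and then letting $\kappa\to1$, we obtain $s\in\overline{\mathcal M}$.

Finally, assume (b). Then $s':=s+\varepsilon(s-s^\circ)$ lies in $\overline{\mathcal M}$, and
$$s=\frac1{1+\varepsilon}s'+\frac\varepsilon{1+\varepsilon}s^\circ.$$
Since $\mathcal M$ is open and convex and contains $s^\circ$, we conclude that $s\in\mathcal M$. ∎

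### D.3 Other proofs

**Proof of Theorem 2.2(ii).** With $\mathcal T$ as in (A4), take
$$s(q):=s^\circ+\frac{\mathcal T(q_1-q_n)}{2n}\,(\mathrm e_1-\mathrm e_n).$$
This function is positive, obeys Walras' law, and is Hölder continuous of every order below $1$. It is constant along $\mathbf 1$, so $M_\chi s=s$.

Suppose that it is consistent on some box. Apply (6.2) near the centre of the box, with $\chi$ supported close to $0$ and $h=t\,\mathrm e_1$, $t>0$. This shows that $r\mapsto\mathcal T(r)-2nC_\chi r$ is non-increasing on some interval. A monotone function is differentiable almost everywhere, which contradicts (A4). ∎
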